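\documentclass[a4paper,10pt]{article}
\usepackage[a4paper,total={426pt,674pt}]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Sharp Poincaré inequality for $W_0^{2,p}$, $p\geq10$, in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $p\geq10$ and in every dimension $d\geq2$, we show that balls minimise the first eigenvalue of the clamped $p$-bilaplacian among open sets of given volume. The range of exponents does not depend on the dimension. It includes the regime $d>2p$, where the reduction to the two-ball problem cannot give the sharp constant.
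\end{abstract}

\section{Introduction}

Let $\Omega$ be a bounded open subset of $\R^d$ and $1<p<\infty$. The Laplacian of a clamped function controls the function itself, through the second-order Poincaré inequality
\[
\int_\Omega|u|^p\leq C_p(\Omega)\int_\Omega|\Delta u|^p,\qquad u\in W_0^{2,p}(\Omega).
\]
The best constant is $C_p(\Omega)=1/\Gamma_p(\Omega)$, where
\begin{equation}\label{eq:eigenvalue}
\Gamma_p(\Omega):=\inf_{u\in W_0^{2,p}(\Omega)\setminus\{0\}}\frac{\int_\Omega|\Delta u|^p}{\int_\Omega|u|^p}
\end{equation}
is the first eigenvalue of the $p$-bilaplacian $u\mapsto\Delta(|\Delta u|^{p-2}\Delta u)$. By the Calderón--Zygmund inequality in $\R^d$ and Rellich's theorem, the infimum is positive and attained, whatever the regularity of $\Omega$. We ask whether, at fixed volume, it is smallest for the ball.

For $p=2$ this is Rayleigh's conjecture on clamped plates. It was settled by Nadirashvili~\cite{N} for $d=2$ and by Ashbaugh and Benguria~\cite{AB} for $d=2,3$. Recent preprints of Suragan~\cite{Su} and of Dai, Sun and Zhang~\cite{DSZ1} treat $d=4,5$, and~\cite{DSZ2} treats $d\geq6$. In the plane, the answer is positive for all $1<p<\infty$, by work of Leylekian~\cite{L} and of Bucur and Laugesen~\cite{BL}, who also allow different exponents in the two norms. For $d\geq3$, the nonlinear results concern the $L^\infty$ norm of $u$, see Katzourakis and Parini~\cite{KP} and~\cite[Theorem~2]{BL}. The question for~\eqref{eq:eigenvalue} is part of~\cite[Conjecture~3]{BL}, and we know of no case in the literature with $d\geq3$ and finite $p\neq2$. We answer it in all dimensions at once, as soon as $p\geq10$.

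\begin{theorem}\label{thm:FK}
Let $d\geq2$ and $10\leq p<\infty$. For every nonempty bounded open set $\Omega\subset\R^d$,
\[
\Gamma_p(\Omega)\geq\Gamma_p(B),
\]
where $B$ is a ball with $|B|=|\Omega|$. If equality holds, then $\Omega$ is a ball up to a set of measure zero.
\end{theorem}

As in the planar case~\cite{L}, the proof also describes the extremal functions.

\begin{theorem}\label{thm:ball}
Let $d\geq2$ and $10\leq p<\infty$. When $\Omega$ is a ball, every minimiser of~\eqref{eq:eigenvalue} is a multiple of a positive, radial, strictly decreasing function.
\end{theorem}

The difficulty lies with functions that change sign. The classical remedy, due to Talenti~\cite{T81} and followed in~\cite{N,AB,L}, is to symmetrise the two \emph{phases} $\{u>0\}$ and $\{u<0\}$ separately. This leads to a problem on two balls, coupled only by the total flux of $\nabla u$ through the nodal set. For $p=2$ and $d\geq4$, the two-ball problem falls below $\Gamma_p(B)$~\cite{AL}. The same happens in our range whenever $d>2p$, see Remark~\ref{rem:two balls}: a second ball of small volume $\epsilon$ costs about $\epsilon^2$ and gains about $\epsilon^{1+2p/d}$. Hence no range of $p$ independent of the dimension can be reached in that way.

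What the two-ball problem forgets is that $|\nabla u|$ is the same on both sides of the nodal set. In the configuration just described, the slope at the boundary of the small ball is much larger than at the boundary of the large one. For an actual function, a steep slope in the small phase has to persist for a while in the large phase, where it creates a deficit in Talenti's inequality. Proposition~\ref{prop:transmission} makes this quantitative, with constants independent of $d$ and $p$, and is the main new ingredient. Proposition~\ref{prop:small} shows that, for $p\geq10$, the deficit outweighs what the small phase can gain. Since the eigenfunction of the ball is not explicit, we argue by duality, and never need the value of $\Gamma_p(B)$.

The level set relations of Lemma~\ref{lem:talenti} are those of Talenti~\cite{T76,T81}. Bochner's identity, with a weight depending on $u$ and $|\nabla u|$, is used for $p=2$ in~\cite{Su}, and related Hessian identities in~\cite{DSZ1,DSZ2}. In~\cite{Su} the strategy is credited to work of Tang and Zhang on buckling. There these identities serve as exact calibrations built from Bessel functions, whereas ours only estimates an error term. Comparing $|\nabla u|^2$ with a function of $u$ is the idea of the $P$-function method~\cite{Sp,M}.

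\medskip
\noindent\textbf{Note.} The threshold $10$ comes from our constants and we do not believe it to be optimal. We expect Theorem~\ref{thm:FK} to hold for all $p\geq2$, but we do not prove this: the paper makes no claim for $p<10$. All decimal numbers below are evaluations of elementary functions.

\section{Proofs}

Throughout, $p\geq10$, $d\geq2$, and
\[
q:=\frac p{p-1},\qquad\alpha:=q-1\leq\frac19,\qquad[z]:=|z|^\alpha\operatorname{sign}z,\qquad c_\alpha:=\int_0^1\Big(\frac1x-1\Big)^\alpha dx=\frac{\pi\alpha}{\sin\pi\alpha}\leq1.021.
\]
We also use the two nonnegative functions
\[
\beta(h,z):=\tfrac1p|h|^p-zh+\tfrac1q|z|^q,\qquad\rho(t):=t^2+25t^4.
\]

Let $B$ be the centred ball of radius $d$. \emph{All volumes, perimeters and integrals in $\R^d$ are divided by the Lebesgue measure of $B$.} Thus $|B|=1$, and a set of volume $x$ has perimeter at least
\[
P(x):=x^{1-1/d}.\qquad\text{We put}\quad\kappa(x):=P(x)^{-2}=x^{-2+2/d}.
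\]
A radial function $v$ on $B$ is viewed as a function of the enclosed volume $x\in(0,1)$, so that $|\nabla v|=P|v'|$ and $\Delta v=(P^2v')'$. Let $\lambda>0$ be the infimum of the quotient in~\eqref{eq:eigenvalue} over the \emph{radial} functions of $W_0^{2,p}(B)$, and set
\[
E(u):=\int|\Delta u|^p-\lambda\int|u|^p.
\]
Both theorems will follow from the next statement.

\begin{theorem}\label{thm:functional}
Let $u\in W^{2,p}(\R^d)$ have compact support, with $|\{u\neq0\}|=1$. Then $E(u)\geq0$. If $E(u)=0$ then, up to a translation and a change of sign, $u$ is radial, positive and strictly decreasing in $B$.
\end{theorem}

\subsection{Reduction to one-dimensional profiles}\label{sec:reduction}

Let $u\in W^{2,p}(\R^d)$ have compact support, with $m:=|\{u>0\}|\in(0,1]$. Write $h:=-\Delta u$ and $s:=|\nabla u|$, and let $w$ be the nonincreasing rearrangement of $u_+$ on $(0,1]$. By the Pólya--Szegő principle, $w$ is locally absolutely continuous and vanishes on $[m,1]$. By Ryff's theorem~\cite{R}, there is a measure-preserving map $\xi:\{u>0\}\to(0,m)$ such that $u=w\circ\xi$ a.e.\ in $\{u>0\}$. For $\varphi$ integrable on $\{u>0\}$, we define its level set average $\av\varphi\in L^1(0,m)$ by
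\[
\int_0^x\av\varphi=\int_{\{\xi<x\}}\varphi,\qquad0<x\leq m.
\]
This is the conditional expectation given $\xi$. Finally we set
\[
\Phi(x):=\int_0^x\av h,\qquad\sigma:=\Phi/P,\qquad\delta:=\kappa\Phi-|w'|.
\]

\begin{lemma}\label{lem:talenti}
One has $\Phi\geq0$ and, almost everywhere in $(0,m)$,
\[
\av{s^2}=\Phi|w'|\leq\sigma^2,\qquad\av s\geq P|w'|,\qquad\delta\geq0,\qquad\av{(s-\sigma)^2}\leq\Phi\delta.
\]
\end{lemma}

\begin{proof}
Both $s$ and $h$ vanish a.e.\ on each level set of $u$. Hence $\phi(t):=\int_{\{u>t\}}h$ is continuous on $[0,\infty)$, and $\Phi=\phi\circ w$. Let $0<x<y<m$. Testing $-\Delta u=h$ with $\min(u,w(x))-\min(u,w(y))$ gives
\[
\int_x^y\av{s^2}=\int_{w(y)}^{w(x)}\phi(t)\,dt=\int_x^y\Phi|w'|.
\]
In particular $\phi\geq0$, so $\Phi\geq0$. The coarea formula and the isoperimetric inequality give
\[
\int_x^y\av s\geq\int_{w(y)}^{w(x)}P(|\{u>t\}|)\,dt=\int_x^yP|w'|.
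\]
Now $\av s^2\leq\av{s^2}$ yields $\delta\geq0$, and hence $\Phi|w'|\leq\sigma^2$. Lastly, $\av{(s-\sigma)^2}\leq\Phi|w'|-2\Phi|w'|+\kappa\Phi^2=\Phi\delta$.
\end{proof}

To any nonnegative nonincreasing $w\in L^p(0,1)$, $w\neq0$, we associate
\begin{equation}\label{eq:potentials}
L:=\lambda\int_0^1w^p,\qquad G(x):=\lambda\int_0^xw^{p-1},\qquad Z_a(x):=\int_x^a\kappa G\qquad(0<a,x\leq1).
\end{equation}
The functions $Z_a$ differ by constants, and belong to $L^q(0,1)$ by Hardy's inequalities. Note that $G/x$ is nonincreasing, while $x^2\kappa G$ is nondecreasing. In particular, $Z_a$ is convex and strictly decreasing. When $w$ is the profile of $u$, Fubini's theorem gives
\begin{equation}\label{eq:L}
L=\int_0^mG|w'|=\int_{\{u>0\}}Z_m(\xi)\,h-\cT,\qquad\text{where}\quad\cT:=\int_0^mG\delta\geq0.
\end{equation}
The quantity $\cT$ is the deficit in Talenti's inequality. The definition of $\lambda$ enters the proof of Theorem~\ref{thm:functional} only through the next lemma.

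\begin{lemma}\label{lem:duality}
With the notation~\eqref{eq:potentials}, let $W:=Z_1+c$, where $c$ is the unique constant such that $\int_0^1[W]=0$. Then $\int_0^1|W|^q\leq L$.
\end{lemma}

\begin{proof}
Let $v$ solve $-\Delta v=[W]\in L^p(B)$, with $v=0$ on $\partial B$. Since $v$ is radial and $[W]$ has mean zero, $v\in W_0^{2,p}(B)$. Therefore $\lambda\|v\|_p^p\leq\int_0^1|W|^q$. By Fubini's theorem and Hölder's inequality,
\[
\int_0^1|W|^q=\int_0^1Z_1[W]=\lambda\int_0^1w^{p-1}v\leq L^{1/q}\lambda^{1/p}\|v\|_p\leq L^{1/q}\Big(\int_0^1|W|^q\Big)^{1/p}.\qedhere
\]
\end{proof}

\subsection{Energy of the two phases}

We begin with the larger phase, and keep track of the deficits.

\begin{proposition}\label{prop:large}
Let $u$ be as in Theorem~\ref{thm:functional}, with $m>1/2$, and put $\epsilon:=1-m=|\{u<0\}|$. After multiplying $u$ by a positive constant, we may assume that
\begin{equation}\label{eq:normalisation}
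W=Z_m-1.
\end{equation}
Then $G(m)\geq5/6$ and, with $\cB:=\int_{\{u>0\}}\beta(h,W(\xi))\geq0$,
\begin{equation}\label{eq:master}
\frac1pE(u)\geq\cB+\cT+\frac5{12}\epsilon^2+\int_{\{u<0\}}\Big(\beta(\Delta u,1)-\frac\lambda p|u|^p\Big).
\end{equation}
\end{proposition}

\begin{proof}
If $W(1/2)$ were positive, convexity would give $W(x)+W(1-x)>0$ for all $x$, contradicting $\int_0^1[W]=0$. Hence $W(m)<0$. As $W$ is homogeneous of degree $p-1$ in $u$, we can arrange that $W(m)=-1$, which is~\eqref{eq:normalisation}.

Suppose that $G(m)=G(1)<5/6$. Then $W(x)\leq-1+\frac56(\frac1x-1)=\frac56(\frac1x-2.2)$. Substituting $t=2.2\,x$ in $\int_0^1[W]=0$, and using $y^\alpha\geq1+\alpha\ln y$, we obtain
\[
c_\alpha\geq\int_1^{2.2}\Big(1-\frac1t\Big)^\alpha dt\geq1.2-\frac{2.2\ln2.2-1.2\ln1.2}9>1.03,
\]
which is false. Thus $G(m)\geq5/6$. Since $\kappa\geq1$, we deduce that $|W(x)|\geq1+\frac56(x-m)$ on $(m,1)$, and therefore $\frac1q\int_m^1|W|^q\geq\frac\epsilon q+\frac5{12}\epsilon^2$.

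Now write $-L/p=-L+L/q$. By~\eqref{eq:L}, \eqref{eq:normalisation} and Lemma~\ref{lem:duality},
\[
\frac1p\int_{\{u>0\}}|h|^p-\frac Lp\geq\cB+\cT-\Phi(m)+\frac\epsilon q+\frac5{12}\epsilon^2.
\]
As $\Delta u$ has integral zero and vanishes a.e.\ on $\{u=0\}$,
\begin{equation}\label{eq:flux}
\Phi(m)=\int_{\{u<0\}}\Delta u.
\end{equation}
Hence $\frac1p\int_{\{u<0\}}|\Delta u|^p=\int_{\{u<0\}}\beta(\Delta u,1)+\Phi(m)-\frac\epsilon q$, and~\eqref{eq:master} follows.
\end{proof}

The next result, applied to $-u$, bounds the last integral in~\eqref{eq:master} from below. It relies on three elementary lemmas proved in the Appendix.

\begin{proposition}\label{prop:small}
Let $u$ be as in Section~\ref{sec:reduction}.
\begin{enumerate}
\item[(i)] If $m\leq3/5$, then $L<\int_{\{u>0\}}|h|^p$.
\item[(ii)] If $m\leq2/5$, and if $m\geq2^{-9}$ or $d\leq2p$, then
\[
\frac Lp\leq\int_{\{u>0\}}\beta(h,1)+\frac{m^2}e.
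\]
\item[(iii)] If $m\leq2^{-9}$ and $d\geq21$, then
\[
\frac Lp\leq\int_{\{u>0\}}\beta(h,1)+\frac1{900}\int_{\{u>0\}}\big(s-\rho(h-1)\big).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Integrals without bounds are taken over $\{u>0\}$.

(i) By~\eqref{eq:L} and Lemma~\ref{lem:hinged}, $L\leq(\int_0^mZ_m^q)^{1/q}(\int|h|^p)^{1/p}<L^{1/q}(\int|h|^p)^{1/p}$.

(ii) For $z\geq0$ we have the identity
\begin{equation}\label{eq:young}
zh=\beta(h,1)-\beta(h,1+z)+\tfrac1q\big((1+z)^q-1\big).
\end{equation}
If $m\geq2^{-9}$, insert it in~\eqref{eq:L} and use Lemma~\ref{lem:scalar} with $y=b=m$. Since $\gamma\ln_+(b/\gamma)\leq b/e$, this gives $L\leq\int\beta(h,1)+L/q+m^2/e$, as claimed. If $m<2^{-9}$ and $d\leq2p$, apply the previous case to $r^2u(\cdot/r)$, where $r>1$ is given by $r^dm=2^{-9}$. We get
\[
r^{d+2p}\frac Lp\leq r^d\int\beta(h,1)+r^{2d}\frac{m^2}e,
\]
and the claim follows again.

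(iii) Put $\eta:=1/900$ and $b:=2^{-9}$. Let $y$ be the largest point of $[0,m]$ at which $G\geq\eta P$. If $y=0$, then $L\leq\eta\int_0^mP|w'|\leq\eta\int s$, and we conclude by~\eqref{eq:beta2} with $z=0$.

Assume that $y>0$. For $x<y$, the monotonicity of $G/x$ shows that $\eta y^{-1/d}x\leq\min(G(x),\eta P(x))$. Define
\[
\hat Z(x):=\int_x^y\kappa(t)\big(G(t)-\eta y^{-1/d}t\big)dt\quad\text{for }x<y,\qquad\hat Z(x):=0\quad\text{for }x\geq y.
\]
Then $0\leq\hat Z\leq Z_y$ on $(0,y)$, and $\int_0^y(Z_y-\hat Z)=\eta\frac d{d+2}y^{1+1/d}$. By Lemma~\ref{lem:talenti},
\[
L-\eta\int s\leq\int_0^y(G-\eta P)|w'|\leq\int_0^y\big(G-\eta y^{-1/d}x\big)\kappa\Phi=\int\hat Z(\xi)\,h.
\]
We apply~\eqref{eq:young} with $z=\hat Z(\xi)$, and estimate its last two terms. Let $\theta$ and $\gamma$ be as in Lemma~\ref{lem:scalar}. Since $(1+\hat Z)^q\leq(1+Z_y)^q-q(Z_y-\hat Z)$, that lemma gives
\[
\frac1q\int_0^y\big((1+\hat Z)^q-1\big)\leq\frac Lq+\frac{\theta yb}e-0.08\,\theta\gamma y-\eta\frac d{d+2}y^{1+1/d}.
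\]
Next, $\hat Z(x)\leq\theta\gamma y/x$, and $(1+t)^9-1\geq9t(1+t)^4$ for $t\geq0$. By the layer cake formula,
\[
\int_0^y\rho\big((1+\hat Z)^{1/9}-1\big)\leq\theta\gamma y\int_0^\infty\frac{\rho'(t)\,dt}{(1+t)^9-1}\leq\theta\gamma y\int_0^\infty\frac{2+100t^2}{9(1+t)^4}\,dt\leq4\theta\gamma y.
\]
Hence~\eqref{eq:beta2} yields $\int\beta(h,1+\hat Z(\xi))\geq\eta\int\rho(h-1)-0.04\,\theta\gamma y$. Altogether, using $\theta\leq(y/b)^{1/d}$,
\[
\frac Lp\leq\int\beta(h,1)+\eta\int\big(s-\rho(h-1)\big)+y^{1+1/d}\Big(\frac{b^{1-1/d}}e-\eta\frac d{d+2}\Big).
\]
For $d\geq21$ one has $b^{1-1/d}/e<10^{-3}<\eta\frac d{d+2}$, so the last term is negative.
\end{proof}

\subsection{Transmission of the gradient across the nodal set}

So far the two phases have interacted only through~\eqref{eq:flux}, as in the two-ball problem. We now show that the deficits of the large phase control the gradient in the small one.

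\begin{proposition}\label{prop:transmission}
In the setting of Proposition~\ref{prop:large}, assume~\eqref{eq:normalisation}, $0<\epsilon\leq2^{-9}$ and $d\geq21$. Then
\[
\int_{\{u<0\}}\big(|\nabla u|-\rho(\Delta u-1)\big)\leq800(\cB+\cT)+300\epsilon^2.
\]
\end{proposition}

\begin{proof}
Fix $D>\cB+\cT$. It suffices to prove the bound with $D$ in place of $\cB+\cT$. We shall build a barrier $R(u)$ lying well above the slope $\sigma$, and integrate Bochner's identity over $\{s>R(u)\}$. Functions of $x\in(0,m)$ are also regarded as functions on $\{u>0\}$, by composition with $\xi$. There we abbreviate $\beta:=\beta(h,W)$.

\medskip
\emph{Step 1: a majorant for the Laplacian.} On $(0,m]$, the function $\bar g:=G/x$ is nonincreasing and at least $5/6$. Set
\[
\tau:=1+\frac56\int_x^mt\kappa(t)\,dt=1+\frac{5d}{12}\big(m^{2/d}-x^{2/d}\big),\quad N_0:=\frac65\bar g(m),\quad N:=Z_m+N_0,\quad F:=N^\alpha.
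\]
Then $N_0\geq1$, and $F$ is decreasing. Writing $\kappa G=x\kappa\bar g$, we find
\begin{equation}\label{eq:N}
N\geq\max(1,|W|),\qquad N_0\tau\leq N\leq\tfrac65\bar g\tau,\qquad F^j\leq\tfrac65\bar g\,\tau^{j/9}\quad(1\leq j\leq4).
\end{equation}
Moreover $Z_m\geq x^2\kappa G\cdot(\frac1x-\frac1m)\geq x\kappa G-\bar g(m)$, so that
\begin{equation}\label{eq:xN}
N\geq x\kappa G=-xN'.
\end{equation}
Thus $xN$ is nondecreasing. It follows that $xF^3$ increases from $0$, and that
\begin{equation}\label{eq:F}
\int_0^xF\leq\tfrac98xF(x),\qquad\int_0^xF^3\leq\tfrac32xF(x)^3.
\end{equation}
Let $\ell:=(|h|-F)_+$. Where $\ell>0$ we have $\beta\geq\beta(|h|,|W|)\geq\beta(|h|,N)$. Hence, by~\eqref{eq:beta1} and $\ell\leq\frac1{18}F+\frac92\ell^2/F$,
\begin{equation}\label{eq:excess}
\beta\geq\frac92\frac NF\ell^2+21F\ell^4,\qquad|h|\leq\frac{19}{18}F+\frac\beta N.
\end{equation}

Let $x_*$ be the largest $x\in(0,m]$ such that $xF^3\leq10D$. For $x\in(x_*,m)$ we have $D\leq xF^3/10$, and therefore
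\begin{equation}\label{eq:upper}
\Phi\leq\tfrac{19}{16}xF+D/N\leq1.3\,xF.
\end{equation}
If in addition $\tau(x)\geq3$, then $W(x)\geq N(x)-2N_0\geq N(x)/3\geq1$. On $\{\xi<x\}$ the definition of $\beta$ then gives $h\geq W^\alpha/q-\beta/W\geq0.9-3\beta/N(x)$. Consequently $\Phi\geq(0.9-0.3N^{-2/3})x\geq\frac34x$ at such points. Integrating this bound, we obtain
\begin{equation}\label{eq:Y}
Y(x):=\int_x^mF\kappa\Phi\geq0.9\,(\tau(x)-3)_+\qquad\text{for }x\in(x_*,m).
\end{equation}
Finally, if $\tau(x)\leq4$, then $x^{2/d}\geq m^{2/d}-7.2/d\geq1-7.21/d$. Since $(1-7.21/d)^{d/2}$ increases with $d\geq21$,
\begin{equation}\label{eq:outer}
\tau(x)\leq4\quad\Longrightarrow\quad x\geq0.012\quad\text{and}\quad x^{-1/d}\leq1.24.
\end{equation}

\medskip
\emph{Step 2: the barrier.} Let $k(t):=10F(|\{u>t\}|)$ for $0<t<w(x_*)$, and $k(t):=0$ for all other real $t$. This is a bounded function. Define $R_0>0$ and $R(t)\geq R_0$ by
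\[
R_0^2:=3\sigma(m)^2+2400D,\qquad R(t)^2:=R_0^2+2\int_0^tk.
\]
We claim that
\begin{equation}\label{eq:barrier}
R(w(x))^2\geq\max\big(3\sigma(x)^2,\,15Y(x)\big)\qquad\text{for }x\in(x_*,m).
\end{equation}
On this interval, \eqref{eq:xN}, \eqref{eq:excess} and~\eqref{eq:upper} give
\[
-(\sigma^2)'=-(\kappa\Phi^2)'\leq2\kappa\Phi\Big(\frac\Phi x+\av{|h|}\Big)\leq5F\kappa\Phi+2.6\frac FG\av\beta.
\]
As $F/G$ is decreasing, we deduce that
\[
3\sigma^2\leq3\sigma(m)^2+15Y+8\frac FG\cB,\qquad R(w)^2=R_0^2+20\int_x^mF|w'|\geq R_0^2+20Y-20\frac FG\cT.
\]
So~\eqref{eq:barrier} will follow from $20DF/G\leq2400D+5Y$. If $\tau\leq4$, then $F/G\leq120$ by~\eqref{eq:N} and~\eqref{eq:outer}. If $\tau\geq4$, then by~\eqref{eq:N} and~\eqref{eq:Y},
\[
20DF/G\leq2F^4/\bar g\leq2.4\,\tau^{4/9}\leq4.5(\tau-3)\leq5Y.
\]
This proves the claim.

\medskip
\emph{Step 3: Bochner's identity.} On $\R^d$, write $R=R(u)$, $k=k(u)$, and
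\[
f:=\Delta u,\qquad c:=3-f,\qquad\psi:=(s^2-R^2)_+^{1/2},\qquad\chi:=\psi^3/s^2,
\]
with $\chi=0$ where $\psi=0$. Because $R\geq R_0>0$, $\chi$ is a $C^1$ function of $(R^2,\nabla u)$ with bounded derivatives. Hence $\chi\in W^{1,3}(\R^d)$, with compact support. The function
\[
\cQ:=\chi\big(|D^2u|^2+fc\big)+\nabla\chi\cdot\big(D^2u\nabla u+c\nabla u\big)
\]
satisfies $\int_{\R^d}\cQ=0$. Indeed, for arbitrary smooth $u$ and $\chi$ this expression is the divergence of $\chi(D^2u\nabla u+(3-\Delta u)\nabla u)$, and the identity extends by density to compactly supported $(u,\chi)\in W^{2,3}\times W^{1,3}$.

We have $\cQ=0$ a.e.\ on $\{\psi=0\}$, and in particular a.e.\ on $\{u=0\}$. On $\{\psi>0\}$, put $\nu:=\nabla u/s$, $A:=D^2u\,\nu$ and $\omega:=\psi^2/s^2\in(0,1)$. Then $s\nabla\chi=\psi\big((3-2\omega)A-3k\nu\big)$. Since $|D^2u|\geq|A|$,
\[
\frac\cQ\psi\geq\omega\Big(|A|^2+fc+(A-3k\nu)\cdot(A+c\nu)\Big)+3(1-\omega)(A-k\nu)\cdot(A+c\nu).
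\]
Minimising each of the two terms over $A\in\R^d$, we arrive at
\begin{equation}\label{eq:Q}
\frac\cQ\psi\geq\omega\Big(fc-\frac18c^2-\frac94kc-\frac98k^2\Big)-\frac34(1-\omega)(c+k)^2.
\end{equation}

\medskip
\emph{Step 4: the positive phase.} Here $|f|\leq F+\ell$ and $|c|\leq4F+\ell$. At almost every point where $s>0$, we have $k=10F$ if $\xi>x_*$, and $k=0$ if $\xi<x_*$. By~\eqref{eq:excess}, we also have $19\psi\ell^2\leq\psi^2/F+5\beta$.

On $\{\xi>x_*\}$, inequality~\eqref{eq:Q} gives
\[
-\cQ\leq\psi\big(208.5F^2+28.5F\ell+\tfrac98\ell^2\big)\leq\psi(220F^2+19\ell^2)\leq220F^2\psi+\psi^2/F+5\beta.
\]
Since $R\geq\sqrt3\sigma$ there,
\[
\psi^2\leq\tfrac32(s-\sigma)^2,\qquad\psi\leq\sqrt3\,(s-\sigma)^2/R.
\]
The first bound follows from $(s-3\sigma)^2\geq0$. The second follows from $\sqrt{t^2-3}\leq2t-3\leq(t-1)^2$, applied to $t=\sqrt3s/R$ when $s\geq R$. By Lemma~\ref{lem:talenti} and~\eqref{eq:upper}, $\av{\psi^2}/F\leq1.95\,x\delta\leq3G\delta$. Likewise,
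\[
F^2\av\psi\leq\sqrt3\,F^2\Phi\delta/R\leq2.1\,G\delta.
\]
To check the last inequality, use~\eqref{eq:N} and~\eqref{eq:upper}--\eqref{eq:barrier}. If $\tau\leq4$, then
\[
\sqrt3F^2\Phi/R\leq F^2P\leq1.2\cdot4^{2/9}\cdot1.24\,G\leq2.1\,G,
\]
while if $\tau\geq4$, then
\[
\sqrt3F^2\Phi/R\leq\frac{\sqrt3\cdot1.3\cdot1.2\,\tau^{1/3}}{\sqrt{13.5(\tau-3)}}\,G\leq1.2\,G.
\]
Thus $\av{-\cQ}\leq465\,G\delta+5\av\beta$ on $(x_*,m)$.

On $\{\xi<x_*\}$, inequality~\eqref{eq:Q} and $\psi\leq s$ give
\[
-\cQ\leq\psi(13F^2+19\ell^2)\leq6.5F^3+7.5s^2/F+5\beta.
\]
Let $M(x):=\frac1x\int_0^x\av\ell$. By Lemma~\ref{lem:talenti} and~\eqref{eq:F},
\[
\av{s^2}\leq(\Phi/x)^2\leq(\tfrac98F+M)^2\leq1.5F^2+7M^2.
\]
Hardy's inequality and~\eqref{eq:excess} give $\int_0^mM^2\leq4\int_{\{u>0\}}\ell^2\leq\frac89\cB$, while $\int_0^{x_*}F^3\leq15D$ by~\eqref{eq:F}. Summing the contributions of the two regions,
\begin{equation}\label{eq:positive}
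-\int_{\{u>0\}}\cQ\leq465\,\cT+5\,\cB+267D+47\,\cB\leq732D.
\end{equation}

\medskip
\emph{Step 5: the negative phase.} In this step all integrals and norms are taken over $\{u<0\}$. There $k=0$ and $R=R_0$. With $t:=f-1$, we have
\[
fc-\tfrac18c^2=\tfrac32+\tfrac32t-\tfrac98t^2\geq\tfrac54-\tfrac72t^2,\qquad\tfrac34c^2\leq4+\tfrac72t^2.
\]
Also $s-R_0\leq\psi\leq s$, and $\psi(1-\omega)=\psi R_0^2/s^2\leq R_0/2$ where $\psi>0$. Hence~\eqref{eq:Q} yields
\[
\cQ\geq\tfrac54s-4R_0-\tfrac72st^2\geq\tfrac54s-4R_0-\tfrac18s^2-25t^4,
\]
and this remains true where $\psi=0$.

Since $P(x)\geq x$ for $x\leq1$, the coarea formula applied to $u_-$ and to $u_-^2$ gives $\int|u|\leq\int s$ and $\|u\|_2\leq2\|s\|_2$. Therefore
\[
\int s^2=\int|u|(1+t)\leq\int s+2\|s\|_2\|t\|_2,\qquad\text{whence}\quad\int s^2\leq2\int s+4\int t^2.
\]
The integral of $\cQ$ over $\{u<0\}$ is at most $732D$, by Step~3 and~\eqref{eq:positive}. We conclude that
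\[
\int s\leq732D+4R_0\epsilon+\int\big(\tfrac12t^2+25t^4\big).
\]
By~\eqref{eq:flux}, $\Phi(m)\leq2\epsilon+\frac14\int t^2$. Thus
\[
4R_0\epsilon\leq7\epsilon\Phi(m)+196\epsilon\sqrt D\leq210\epsilon^2+49D+\tfrac12\int t^2,
\]
and finally $\int(s-\rho(t))\leq781D+210\epsilon^2$.
\end{proof}

\subsection{Conclusions}

\begin{proof}[Proof of Theorem~\ref{thm:functional}]
Changing the sign of $u$ if necessary, assume that $\epsilon:=|\{u<0\}|\leq1/2$. If $\epsilon\geq2/5$, both phases have volume at most $3/5$. Proposition~\ref{prop:small}(i), applied to $u$ and to $-u$, then gives $E(u)>0$.

Let now $\epsilon<2/5$, and normalise $u$ by~\eqref{eq:normalisation}. Suppose first that $\epsilon>0$. If $\epsilon\geq2^{-9}$ or $d\leq20$, then~\eqref{eq:master} and Proposition~\ref{prop:small}(ii), applied to $-u$, give
\[
\frac1pE(u)\geq\Big(\frac5{12}-\frac1e\Big)\epsilon^2>0.
\]
Otherwise $\epsilon<2^{-9}$ and $d\geq21$. Combining~\eqref{eq:master}, Proposition~\ref{prop:small}(iii) for $-u$, and Proposition~\ref{prop:transmission}, we get
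\[
\frac1pE(u)\geq\cB+\cT+\frac5{12}\epsilon^2-\frac{800(\cB+\cT)+300\epsilon^2}{900}\geq\frac{\epsilon^2}{12}>0.
\]

It remains to treat $\epsilon=0$, in which case~\eqref{eq:master} reads $E(u)\geq p(\cB+\cT)\geq0$. Assume that $E(u)=0$. From $\cB=0$ we get $h=[W(\xi)]$, so that $\Phi(x)=\int_0^x[W]>0$ on $(0,1)$. From $\cT=0$ we get $|w'|=\kappa\Phi>0$ a.e. If $u^*$ denotes the Schwarz symmetrisation of $u$, Lemma~\ref{lem:talenti} then gives
\[
\int|\nabla u|^2=\int_0^1\Phi|w'|=\int_0^1P^2|w'|^2=\int|\nabla u^*|^2.
\]
By the theorem of Brothers and Ziemer~\cite{BZ}, a nonnegative compactly supported function of $W^{1,2}(\R^d)$ which satisfies this equality, and for which $\nabla u^*\neq0$ a.e.\ in $\{0<u^*<\sup u^*\}$, is a translate of $u^*$. This applies to $u$ and ends the proof.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:FK} and~\ref{thm:ball}]
By scaling, assume that $|\Omega|=|B|=1$. Let $u$ be a minimiser for $\Gamma_p(\Omega)$, extended by zero, and define $r\geq1$ by $r^d|\{u\neq0\}|=1$. Theorem~\ref{thm:functional}, applied to $u(\cdot/r)$, gives
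\[
\Gamma_p(\Omega)\geq r^{2p}\lambda\geq\lambda\geq\Gamma_p(B).
\]
If $\Gamma_p(\Omega)=\Gamma_p(B)$, then $r=1$ and $E(u)=0$. Hence $u$ or $-u$ is positive, radial and strictly decreasing on a ball of volume $1$. As $u$ vanishes outside $\Omega$, this ball coincides with $\Omega$ up to a null set. The case $\Omega=B$ is Theorem~\ref{thm:ball}.
\end{proof}

\begin{remark}\label{rem:two balls}
The two-ball problem of~\cite{L} minimises $(\int|\Delta v_1|^p+\int|\Delta v_2|^p)/(\int|v_1|^p+\int|v_2|^p)$ over pairs of radial functions on two balls of total volume $1$, which vanish on the boundaries and have equal fluxes there. Let us check that its infimum is below $\Gamma_p(B)$ when $d>2p$. Let $U>0$ be a minimiser on $B$, normalised by~\eqref{eq:normalisation}. We have seen that $-\Delta U=[W]$, so $\Phi(1-\epsilon)\sim\epsilon$ and $U(1-\epsilon)=O(\epsilon^2)$ as $\epsilon\to0$. Take $v_1:=U-U(1-\epsilon)$ on the ball of volume $1-\epsilon$, and let $v_2$ solve $-\Delta v_2=\Phi(1-\epsilon)/\epsilon$ on the ball of volume $\epsilon$, with zero boundary values. The pair is admissible. By Jensen's inequality, the numerator is at most $\int_B|\Delta U|^p$. The denominator is at least $\int_BU^p-C\epsilon^2+C^{-1}\epsilon^{1+2p/d}$, which exceeds $\int_BU^p$ for small $\epsilon$.
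\end{remark}

\appendix
\section*{Appendix}

In the first two lemmas, $w\in L^p(0,1)\setminus\{0\}$ is any nonnegative nonincreasing function, and we use the notation~\eqref{eq:potentials}. Both proofs compare $Z_a$ with the function $1/x$. Since $\int_0^\infty(\frac1x-r)_+^\alpha dx=c_\alpha r^{\alpha-1}$, an integration in $r$ gives
\begin{equation}\label{eq:euler}
\int_0^\infty\Big(\big(\tfrac1x-r_1\big)_+^q-\big(\tfrac1x-r_2\big)_+^q\Big)dx=qc_\alpha\frac{r_2^\alpha-r_1^\alpha}\alpha\qquad(0\leq r_1\leq r_2).
\end{equation}

\begin{lemma}\label{lem:hinged}
For $0<a\leq3/5$, one has $\int_0^aZ_a^q<(5a/3)^{2q/d}L$.
\end{lemma}

\begin{proof}
Replacing $w$ by $x\mapsto w(5ax/3)$, we reduce to $a=3/5$. By Lemma~\ref{lem:duality}, it suffices to show that
\[
S:=\int_0^1\big(|Z_a-c|^q-(Z_a)_+^q\big)>0\qquad\text{for every }c\in\R.
\]
This is clear for $c\leq0$, so let $c>0$. By homogeneity we may assume that $a^2\kappa(a)G(a)=1$. Since $x^2\kappa G$ is nondecreasing, $Z_a(x)\leq\frac1x-\frac53$ on the whole of $(0,1)$. The function $z\mapsto|z-c|^q-z_+^q$ is nonincreasing. Hence, with $r:=c+\frac53$, formula~\eqref{eq:euler} gives
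\[
S\geq\int_0^1\Big(\big|\tfrac1x-r\big|^q-\big(\tfrac1x-\tfrac53\big)_+^q\Big)dx=r^\alpha\int_1^r\Big(1-\frac1t\Big)^qdt-qc_\alpha\frac{r^\alpha-(5/3)^\alpha}\alpha.
\]
Now $(1-\frac1t)^q\geq(1-\frac{10}{9t})_+$ for $t\geq1$, and $qc_\alpha\leq1.135$. Thus
\[
r^{-\alpha}S\geq r-\frac{10}9-\frac{10}9\ln\frac{9r}{10}-1.135\ln\frac{3r}5.
\]
The right-hand side is minimal at $r=\frac{10}9+1.135$, where it exceeds $0.01$.
\end{proof}

\begin{lemma}\label{lem:scalar}
Let $2^{-9}\leq b\leq2/5$ and $0<y\leq b$. Put $\theta:=(y/b)^{2/d}$ and $\gamma:=y\kappa(y)G(y)/\theta$. Then $Z_y(x)\leq\theta\gamma y/x$ on $(0,y)$, and
\[
\int_0^y\big((1+Z_y)^q-1\big)\leq L+q\theta\gamma y\Big(\ln_+\frac b\gamma+H(b)\Big),
\]
where $H(b):=\ln\frac1b+0.24(1-b)-9+9.73\,b^{2/9}$. Moreover $H(b)\leq0$, and $H(2^{-9})\leq-0.08$.
\end{lemma}

\begin{proof}
The function $H$ is convex in $\ln b$ for $b\leq1$, with $H(2^{-9})=-0.089\ldots$ and $H(2/5)=-0.002\ldots$ This proves the last assertion.

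Put $\mu:=5b/3<1$, $z(t):=Z_y(yt)/\theta$ and $v(t):=Z_{y/\mu}(yt)/\theta$. As $x^2\kappa G$ is nondecreasing,
\begin{equation}\label{eq:pair}
0\leq z\leq\gamma\big(\tfrac1t-1\big)\ \text{ and }\ v\geq z+\gamma(1-\mu)\ \text{ on }(0,1),\qquad v\geq\gamma\big(\tfrac1t-\mu\big)\ \text{ on }(1,\tfrac1\mu).
\end{equation}
This contains the pointwise bound on $Z_y$. Lemma~\ref{lem:hinged} with $a=y/\mu$ gives $y\int_0^{1/\mu}v^q\leq L$. By convexity, and since $\theta\leq1$,
\[
\int_0^y\big((1+Z_y)^q-1\big)-L\leq\theta y\Lambda,\qquad\Lambda:=\int_0^1\big((1+z)^q-1\big)-\int_0^{1/\mu}v^q.
\]
It remains to show that $\Lambda\leq q\gamma(\ln_+\frac b\gamma+H(b))$ for every pair $(z,v)$ satisfying~\eqref{eq:pair}.

Assume first that $\gamma\leq b$. Then $(1+z)^q-(z+\gamma(1-\mu))^q$ increases with $z$, so
\[
\Lambda\leq-1+\int_0^1\Big(\big(1-\gamma+\tfrac\gamma t\big)^q-\big(\tfrac\gamma t\big)^q\Big)dt+\gamma^q\int_0^\infty\Big(t^{-q}-\big(\tfrac1t-\mu\big)_+^q\Big)dt-\frac{\gamma^q}\alpha.
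\]
After an integration by parts, the first integral equals $1-\gamma^q+q\gamma J$, where
\[
J:=\int_\gamma^\infty\frac{(1-\gamma+t)^\alpha-t^\alpha}t\,dt\leq\ln\frac1\gamma-\frac{1-\gamma^\alpha}\alpha+\Big(\alpha+\frac\alpha{1-\alpha}\Big)(1-\gamma).
\]
Here we bounded $(1-\gamma+t)^\alpha$ by $1+\alpha t$ for $t<1$, and by $t^\alpha+\alpha(1-\gamma)t^{\alpha-1}$ for $t>1$. Using~\eqref{eq:euler} for the second integral, we obtain
\[
\frac\Lambda{q\gamma}\leq\ln\frac1\gamma+0.24(1-\gamma)+\frac{c_\alpha(\gamma\mu)^\alpha-1}\alpha.
\]
By the integral formula for $c_\alpha$, the function $\alpha\mapsto c_\alpha(\gamma\mu)^\alpha$ is convex, and it equals $1$ at $\alpha=0$. The last quotient is therefore at most its value at $\alpha=1/9$, which is less than $9.73(\gamma b)^{1/9}-9$. Finally, $0.24(1-\gamma)+9.73(\gamma b)^{1/9}$ increases with $\gamma\in(0,b]$. Hence $\Lambda\leq q\gamma(\ln\frac b\gamma+H(b))$.

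If $r:=\gamma/b>1$, the pair $(z/r,v/r)$ satisfies~\eqref{eq:pair} with $b$ in place of $\gamma$. As $(1+z)^q-1\leq(r+z)^q-r^q$, the first case gives $\Lambda\leq r^qqbH(b)\leq q\gamma H(b)$.
\end{proof}

\begin{lemma}\label{lem:beta}
For $z\geq1$ and $t\geq0$,
\begin{equation}\label{eq:beta1}
\beta(z^\alpha+t,z)\geq\tfrac92z^{1-\alpha}t^2+21z^\alpha t^4.
\end{equation}
For $z\geq0$ and $h\in\R$,
\begin{equation}\label{eq:beta2}
\rho(h-1)\leq900\,\beta(h,1+z)+8\rho\big((1+z)^{1/9}-1\big).
\end{equation}
\end{lemma}

\begin{proof}
We have $\beta(z^\alpha+t,z)=z\int_0^t\big((1+rz^{-\alpha})^{p-1}-1\big)dr$. Since $(1+x)^{p-1}-1\geq9x+84x^3$ for $x\geq0$, and $z^{1-3\alpha}\geq z^\alpha$, we get~\eqref{eq:beta1}.

If $h\geq1$, put $t:=(h-(1+z)^\alpha)_+$. Then $\rho(h-1)\leq8\rho(t)+8\rho((1+z)^{1/9}-1)$, and~\eqref{eq:beta2} follows from~\eqref{eq:beta1}. If $h<1$, then
\[
\beta(h,1+z)\geq\beta(h,1)=\int_h^1\big(1-|r|^{p-2}r\big)dr\geq\frac12\int_h^1(1-r^3)\,dr\geq\max\Big(\frac{3(1-h)^2}{16},\frac{(1-h)^4}{32}\Big),
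\]
because $1+r+r^2\geq\max(\frac34,\frac14(1-r)^2)$. As $\frac{16}3+25\cdot32<900$, \eqref{eq:beta2} follows again.
\end{proof}

\end{document}
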